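\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{invariant}{Invariant}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\Lag}{\mathcal{L}}

\title{Scalable Algorithms for Weighted Matching in General Graphs\\ in $\tO(1/\sqrt{\eps})$ Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Auction algorithms and their relatives find a near-optimal matching by repeatedly posting vertex prices and collecting edges that the prices fail to pay for. The number of repetitions governs the number of passes in the streaming model and the number of rounds in distributed models. For a $(1-\eps)$-approximation, the auctions of Assadi, Liu and Tarjan and of Liu, Ke and Khuller use $1/\eps^2$ or more repetitions on bipartite graphs. Sampling algorithms use $O(\log n/\eps)$ on general graphs, and this linear dependence on $1/\eps$ has stood for more than a decade.

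We show that $O(\log^3 n/\sqrt{\eps})$ passes and $\tO(n/\eps^3)$ space suffice to compute a $(1-\eps)$-approximate maximum weight matching in a general graph. The same pass bound holds for maximum weight $b$-matching, with $n$ replaced by $\sum_v b_v$ in the space bound. The algorithm is randomized and runs in polynomial time. It has the same round complexity in dynamic streams, in the blackboard model, and in the massively parallel computation model. The main idea is to choose a family of metrics together with the prices. The metrics expose expander-like structure among the near-optimal solutions, and this structure keeps later prices nearly fixed on the edges of an optimum that the algorithm has not yet stored.
\end{abstract}

\section{Introduction}

Maximum matching is a standard test of what can be computed on a graph that is too large to hold in one place. Classical algorithms search for augmenting paths, and following a path takes many sequential accesses to the input. In the streaming, distributed and massively parallel computation (MPC) models, the number of sequential accesses is the main cost.

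The auctions of Bertsekas~\cite{Ber81} and of Demange, Gale and Sotomayor~\cite{DGS86} replace path searches by price updates. Dobzinski, Nisan and Oren~\cite{DNO14} turned them into a blackboard protocol that finds a $(1-\eps)$-approximate bipartite matching in $O(\log n/\eps^2)$ rounds. Assadi, Liu and Tarjan~\cite{ALT21} obtained a streaming version with $O(1/\eps^2)$ passes. Liu, Ke and Khuller~\cite{LKK23} extended that version to bipartite maximum weight matching and to unweighted bipartite $b$-matching, and proposed auctions as a common approach to all of these models.

This line of work asks how many rounds of interaction are needed to come within $\eps$ of the optimum. The auction of~\cite{ALT21} can take $\Omega(1/\eps^2)$ iterations~\cite{KNWW26}. If logarithmic factors are allowed, then $\tO(1/\eps)$ rounds are achieved by three different methods: deferred sparsification~\cite{AG18}, solvers for box-simplex games~\cite{AJJ22}, and reweighted sampling~\cite{Ass25}. This is a natural place to stop, since augmenting paths of length about $1/\eps$ must be eliminated. We show that about $1/\sqrt{\eps}$ rounds are enough, even with odd cycles, edge weights and vertex capacities.

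\paragraph{Summary of Results}
Both theorems below are proved in Section~\ref{sec:alg}. The first is the case $b\equiv 1$ of the second.

\begin{theorem}[Maximum Weight Matching]\label{thm:mwm}
For every $\eps\in(0,1)$, a randomized polynomial-time algorithm computes, with high probability, a $(1-\eps)$-approximate maximum weight matching of a general graph in $O(\log^3 n/\sqrt{\eps})$ passes and $\tO(n/\eps^3)$ space. The stream may contain deletions. The algorithm also runs in $O(\log^3 n/\sqrt{\eps})$ rounds of the blackboard model with $\tO(n/\eps^3)$ bits of total communication, and in $O(\log^3 n/\sqrt{\eps})$ MPC rounds with $\tO(n/\eps^3)$ space per machine and $\tO(m+n/\eps^3)$ total space.
\end{theorem}

The best previous semi-streaming bounds for this problem are $O(\eps^{-1}\log n/\log\log n)$ passes~\cite{AG18,Ass25} and $O(\eps^{-2}\log(1/\eps))$ passes~\cite{Che26}. These algorithms also use $\tO(n\cdot\mathrm{poly}(1/\eps))$ space. Theorem~\ref{thm:mwm} improves the dependence on $1/\eps$ quadratically, and it uses asymptotically fewer passes whenever $\eps\le 1/\log^5 n$.

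\begin{theorem}[Maximum Weight $b$-Matching]\label{thm:bm}
All statements of Theorem~\ref{thm:mwm} hold for maximum weight $b$-matching in general graphs, with $n/\eps^3$ replaced by $\left(\sum_v b_v\right)/\eps^3$.
\end{theorem}

The $b$-matching algorithm of~\cite{LKK23} takes $O(1/\eps^2)$ passes on unweighted bipartite graphs. In general graphs, the known dependence on $1/\eps$ is at least linear~\cite{AG18,GGM22}. Table~\ref{tab:results} collects the comparisons.

Two questions remain open. Our pass bound depends on $n$, so it does not answer Assadi's question of whether $O(1/\eps)$ passes suffice for constant $\eps$~\cite{Ass25}. Our space bound depends on $\eps$, so setting $\eps=1/n$ does not give a semi-streaming algorithm for exact matching. We have not optimized constants or logarithmic factors.

\begin{table}[htb]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{lll}
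\toprule
Model & Previous results & This paper\\
\midrule
Streaming & $O(\eps^{-1}\log n/\log\log n)$ \cite{AG18,Ass25} & $O(\eps^{-1/2}\log^3 n)$\\
 & $O(\eps^{-2}\log(1/\eps))$ \cite{Che26} & \\
Dynamic streaming & $O(\eps^{-1}\log n)$ \cite{AG18} & $O(\eps^{-1/2}\log^3 n)$\\
Blackboard & $O(\eps^{-8}\log n)$, bipartite \cite{LKK23} & $O(\eps^{-1/2}\log^3 n)$\\
 & $O(\eps^{-1}\log n)$, by simulating \cite{Ass25} & \\
MPC & $O(\eps^{-7}\log\log n)$, bipartite \cite{LKK23} & $O(\eps^{-1/2}\log^3 n)$\\
 & $O(\eps^{-1}\log n)$ \cite{AG18} & \\
\bottomrule
\end{tabular}
\caption{Passes or rounds for $(1-\eps)$-approximate maximum weight matching. Space, total communication, or space per machine is $\tO(n\cdot\mathrm{poly}(1/\eps))$ throughout. The blackboard protocol of~\cite{LKK23} also keeps each individual message short, whereas we bound only the total.}
\label{tab:results}
\end{table}

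\paragraph{Closest Prior Work}
Our sampling rule, which doubles the importance of violated edges, is that of Assadi~\cite{Ass25} and goes back to Clarkson~\cite{Cla95}. Terao~\cite{Ter26} and Chen~\cite{Che26} recently handled general graphs by pricing only the vertices and leaving the odd sets to a computation on a stored subgraph. We do the same. The function $f_K$ and the residual term in~\eqref{eq:fF} are weighted versions of Terao's, and Lemma~\ref{lem:dual} extends a lemma of his to weighted $b$-matchings. The part of our argument that goes below $1/\eps$ is the bound on price movement in Invariant~\ref{inv:rigid}, together with the procedure that re-establishes it at each level of accuracy.

\subsection{Other Related Works}

\paragraph{General Matching}
Fischer, Mitrovi\'c and Uitto~\cite{FMU22} gave the first $\mathrm{poly}(1/\eps)$-pass algorithm for general graphs. For unweighted graphs the best bound independent of $n$ is now $O(1/\eps^2)$~\cite{Ter26,Che26}. In dynamic streams, a constant-factor approximation takes $\Theta(\log\log n)$ passes~\cite{ABK25}.

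\paragraph{Bipartite Matching}
An exact maximum cardinality matching of a bipartite graph can be found in $\tO(n)$ space and $n^{2/3+o(1)}$ passes~\cite{AJJ22,HLMT26}. This is fewer than $1/\eps$ passes only when $\eps$ is polynomially small in $n$.

\paragraph{Lower Bounds}
A single pass cannot beat the ratio $1/2$ by a constant~\cite{AJX26}. For constant $\eps$, a $(1-\eps)$-approximation requires $\Omega(\log(1/\eps))$ passes. This was first proved conditionally~\cite{AS23} and is now known unconditionally~\cite{LNNS26}.

\paragraph{Metrics and Regularization}
We use the duality between metrics and multicommodity flows in the manner of Leighton and Rao~\cite{LR99}. Our potential $\psi$ is close to the exponential potential used for hop-constrained expander decompositions~\cite{HRG22}. The penalty $\Phi$ is the relative entropy regularizer from online covering~\cite{BCN14}.

\section{Preliminaries}

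The input is a simple graph $G=(V,E)$ with $V=\{1,\dots,n\}$ and $m$ edges. Each edge has a positive weight $w_e$ that fits in $O(\log n)$ bits, and each vertex has an integer capacity $1\le b_v\le n$. A \emph{$b$-matching} is a set of edges containing at most $b_v$ edges at each vertex $v$. We write $(x)_+=\max(x,0)$, and $\tO$ hides factors polylogarithmic in $n$. Table~\ref{tab:notation} lists the recurring symbols.

\begin{table}[htb]
\centering
\begin{tabular}{cl}
\toprule
Symbol & Meaning\\
\midrule
$N$, $\Lambda$ & $N=\sum_v b_v\le n^2$ and $\Lambda=\lceil 10\log_2 n\rceil$\\
$\opt(K)$ & largest weight of a $b$-matching inside $K\subseteq E$\\
$M^*$, $\opt$ & a fixed optimal $b$-matching of $G$, and its weight\\
$y_v$, $y(e)$ & price of $v$, and $y_u+y_v$ for $e=\{u,v\}$\\
$K$, $\Delta$ & stored edges, and error bound of the current phase\\
$s_v$, $g_i$, $\xi_i$, $r_i$ & cap, deviation, certificate weight, radius\\
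\bottomrule
\end{tabular}
\caption{Notation.}
\label{tab:notation}
\end{table}

\subsection{Scalable Model Definitions}

In all models, $n$ and the capacities are known in advance.

\paragraph{Semi-streaming model}
The algorithm reads the edges in an adversarial order, possibly several times, using $\tO(N\cdot\mathrm{poly}(1/\eps))$ space. A \emph{dynamic} stream both inserts and deletes weighted edges, and the input is the graph left at the end.

\paragraph{Blackboard distributed model}
The edges are divided among $n$ players. In each round the players simultaneously write messages on a board that all can read. We count rounds and the total number of bits written.

\paragraph{Massively parallel computation (MPC) model}
The edges are divided among machines of bounded space. In each round, a machine may send and receive as much data as it can store. We count rounds, space per machine, and total space.

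\section{A Price-Based Algorithm for $(1-\eps)$-Approximate Maximum Weight $b$-Matching}\label{sec:alg}

We first describe the algorithm independently of the model. It accesses the graph in \emph{rounds}, each of which draws one sample of edges. Every sampled edge is stored for good.

\paragraph{Input Specifications}
We assume that $n$ exceeds an absolute constant and that $\eps\ge 1/n$, since otherwise the whole graph can be stored. We also assume $\eps\le 1/4$, and that the weights are scaled so that $1\le\opt\le 2$. Since $w_{\max}\le\opt\le n^2w_{\max}$, one of $O(\log n)$ powers of two gives such a scaling. We try all of them in parallel and return the best result. After scaling, every weight is at most $2$, and it suffices to reach additive error $O(\eps)$.

\paragraph{Notation}
A \emph{price vector} is a point $y\in[0,4]^V$. For $K\subseteq E$, define
\begin{equation}\label{eq:fF}
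f_K(y)=\sum_v b_vy_v+\max_{M}\sum_{e\in M}\big(w_e-y(e)\big),
\qquad
F_K(y)=f_K(y)+2\eps^2\sum_{e\in K}\big(w_e-y(e)\big)_+ ,
\end{equation}
where $M$ ranges over the $b$-matchings inside $K$. Both functions are convex in $y$ and nondecreasing in $K$. They satisfy weak duality and approximate strong duality.

\begin{observation}\label{obs:weak}
Every $b$-matching $M\subseteq E$ satisfies $f_K(y)\ge w(M\cap K)+\sum_{e\in M\setminus K}y(e)$. In particular, $f_K(y)\ge\opt(K)$.
\end{observation}

\begin{proof}
Use $M\cap K$ in the maximum, and note that $\sum_v b_vy_v\ge\sum_{e\in M}y(e)$.
\end{proof}

\begin{lemma}\label{lem:dual}
For every $K\subseteq E$, some price vector $y$ satisfies $F_K(y)\le\opt(K)+8\eps$.
\end{lemma}

The proof, in Appendix~\ref{app:dual}, is the only place where odd sets appear. For the analysis we fix a price vector $y^*$ with $F_E(y^*)\le\opt+8\eps$.

\subsection{Detailed Algorithm}

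Algorithm~\ref{alg:main} proceeds in phases, each of which halves an error bound $\Delta$. Between phases it keeps a \emph{certificate} $(K,s,\xi)$. Here $K$ is the set of stored edges, $s\in[0,2]^V$ is a vector of \emph{caps}, and $\xi$ assigns a nonnegative weight to each element of $K\cup V$. The \emph{deviations} of a price vector $y$ are
\[
g_e(y)=|w_e-y(e)|\quad(e\in K),\qquad g_v(y)=(y_v-s_v)_+\quad(v\in V).
\]
They are convex in $y$ and at most $8$. A phase has $2k$ rounds and uses the parameters
\[
k=\left\lceil\frac{2\cdot10^7\Lambda^3}{\sqrt\Delta}\right\rceil,\quad
\kappa=\frac{k}{16\Lambda},\quad
\gamma=\frac{\sqrt\Delta}{128\Lambda},\quad
\eta=\frac{\Delta}{32N},\quad
S=200k\left(n\Lambda^2+\frac{N}{\eps^2}\right).
\]
Throughout a phase, $K$, $s$, $\xi$ and $g$ refer to the certificate held at its start, and $K_t$ is the set of edges stored after the sample of round $t$.

\paragraph{New caps}
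The phase begins by computing an optimal $b$-matching $M$ of $K$. For each vertex $v$, list the weights of the edges of $M$ at $v$, and pad the list with zeros to length $b_v$. Let $s'_v$ be a median entry, so that at least $b_v/2$ entries are at most $s'_v$ and at least $b_v/2$ are at least $s'_v$.

\paragraph{Metrics}
The \emph{scales} are the $\Lambda$ numbers $\sigma\in\{1,\frac12,\dots,2^{1-\Lambda}\}$. For each scale, let
\[
P_\sigma=\{v^+,v^-: s'_v>\sigma\},\qquad X_\sigma=P_\sigma\cup\{o\},
\]
where $v^+,v^-$ are two copies of $v$ and $o$ is one extra point. Put $b_{v^+}=b_{v^-}=b_v$. The \emph{ends} at scale $\sigma$ of an edge $e=\{u,v\}$ with $u<v$ are $u^+$ and $v^-$, each replaced by $o$ if it is not in $P_\sigma$. For a pseudometric $h$ on $X_\sigma$, we write $h(e)$ for the distance between the ends of $e$.

Let $\mathcal D$ be the set of tuples $d=(d_\sigma)$ in which $d_\sigma$ is a pseudometric on $X_\sigma$ with values at most $\Lambda$. Define
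\[
\ell_d(e)=\sum_\sigma\sigma\,d_\sigma(e),\qquad
\psi(d)=\sum_\sigma\sigma\sum_{p\in P_\sigma}b_p\ln\sum_{q\in X_\sigma}\omega_q\exp\big(-d_\sigma(p,q)\big),
\]
where $\omega_o=2n$ and $\omega_q=1$ for $q\ne o$. The function $\psi$ is convex, and it does not increase when a distance grows. It is nonnegative because of the terms with $q=p$.

\paragraph{Choosing the prices}
For each $i\in K\cup V$ we keep a \emph{radius} $r_i$, which bounds all deviations $g_i$ seen so far in the phase. Exceeding a radius incurs the penalty
\[
\Phi(x,r)=x\ln(x/r)-x+r\ \text{ for } x\ge r,\qquad \Phi(x,r)=0\ \text{ for } x\le r .
\]
This function is convex, nondecreasing and differentiable in $x$, with derivative $\ln(\max(x,r)/r)$. Round $t$ computes a saddle point $(y_t,d_t,\lambda^t)$ of
\begin{equation}\label{eq:lag}
\Lag_t(y,d,\lambda)=f_{K_t}(y)+\sum_{e\in K_t}\lambda_e\big(w_e+\gamma\ell_d(e)-y(e)\big)+\gamma\sqrt\Delta\,\psi(d)+\kappa\sum_{i\in K\cup V}\xi_i\,\Phi\big(g_i(y),r^{t-1}_i\big).
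\end{equation}
We minimize over price vectors $y$ and $d\in\mathcal D$, and maximize over $\lambda\in[0,\eps^2]^{K_t}$. The function is continuous, convex in $(y,d)$ and affine in $\lambda$, and the domains are compact and convex. Hence a saddle point exists. Appendix~\ref{app:solve} shows how to compute a sufficiently accurate one in small space. We set $\lambda^t_e=0$ for $e\notin K_t$. At the saddle point, the second term of~\eqref{eq:lag} equals
\[
R_t=\eps^2\sum_{e\in K_t}\big(w_e+\gamma\ell_{d_t}(e)-y_t(e)\big)_+ .
\]

\paragraph{Summaries}
Next we compress $(y_t,d_t)$. Let $\tilde y_t$ be $y_t$ rounded up to multiples of $\eta$. For each scale, build a greedy spanner~\cite{ADD93} on $X_\sigma$ as follows. Go through the pairs at $d_{t,\sigma}$-distance at most $1/\Lambda$, and insert a pair unless it is already joined by a path of at most $\Lambda$ inserted pairs. The resulting graph has girth greater than $\Lambda+1$. A graph with $\nu$ vertices and at least $2\nu$ edges has a cycle of length at most $2\log_2\nu+2$, so the spanner has at most $6n$ edges. The \emph{summary} of round $t$ consists of $\tilde y_t$ and the $\Lambda$ spanners.

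An edge $e=\{u,v\}\in E$ is \emph{near} at scale $\sigma$ if its ends are at most $\Lambda$ hops apart in the spanner, and \emph{far} otherwise. A near edge has $d_{t,\sigma}(e)\le1$. A far edge has $d_{t,\sigma}(e)>1/\Lambda$ and $\sigma<\max(s'_u,s'_v)$. Let $\beta_t(e)$ be the sum of the scales at which $e$ is far. Then
\begin{equation}\label{eq:beta}
\beta_t(e)\le\Lambda\,\ell_{d_t}(e)\qquad\text{and}\qquad\beta_t(e)\le2(s'_u+s'_v).
\end{equation}

\begin{definition}[Happy]
An edge $e\in E$ is \emph{happy} in round $t$ if $\tilde y_t(e)+\eta\ge w_e+\frac{\gamma}{\Lambda}\beta_t(e)$, and \emph{unhappy} otherwise.
\end{definition}

The \emph{importance} of an edge $e\notin K_{t-1}$ is $I_t(e)=2^j$, where $j$ is the number of earlier rounds of this phase in which $e$ was unhappy. Let $Q_t$ be the total importance of $E\setminus K_{t-1}$.

\begin{algorithm}[htb]
\caption{Maximum Weight $b$-Matching in General Graphs}\label{alg:main}
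\begin{algorithmic}[1]
\State $K\gets\emptyset$, $\Delta\gets2$, and $s_v\gets0$, $\xi_v\gets b_v$ for all $v\in V$.
\While{$\Delta\ge128\eps$}
  \State Compute an optimal $b$-matching $M$ of $K$ and the new caps $s'$.
  \State $K_0\gets K$, and $r^0_i\gets n^{-4}$ for all $i\in K\cup V$.
  \For{$t=1,\dots,2k$}
    \State Sample each $e\in E\setminus K_{t-1}$ independently with probability $\min(1,S\,I_t(e)/Q_t)$.\label{line:sample}
    \State Let $K_t$ be $K_{t-1}$ together with the sample.
    \State Compute a saddle point $(y_t,d_t,\lambda^t)$ of $\Lag_t$, and the summary of round $t$.\label{line:saddle}
    \State $r^t_i\gets\max\big(r^{t-1}_i,g_i(y_t)\big)$ for all $i\in K\cup V$.
  \EndFor
  \State $K'\gets K_{2k}$ and $\bar\lambda\gets\frac1k\sum_{t=k+1}^{2k}\lambda^t$.
  \State $\xi'_e\gets\bar\lambda_e/2$ for $e\in K'$, and $\xi'_v\gets b_v/64$ for $v\in V$.
  \State $(K,s,\xi,\Delta)\gets(K',s',\xi',\Delta/2)$.
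\EndWhile
\State \Return an optimal $b$-matching of $K$.
\end{algorithmic}
\end{algorithm}

\subsection{Analysis}

For a finite nonempty set $Y$ of price vectors, the \emph{oscillation} of an edge $e$ is $\osc_Y(e)=\max_{y,y'\in Y}|y(e)-y'(e)|$. We show that the certificate satisfies two invariants between phases.

\begin{invariant}[Tightness]\label{inv:tight}
Every price vector $y$ satisfies $\xi\cdot g(y)\le F_K(y)-\opt+\Delta$.
\end{invariant}

\begin{invariant}[Rigidity]\label{inv:rigid}
Let $Y$ be a finite nonempty set of price vectors, and let $r\in\mathbb R^{K\cup V}$ satisfy $g(y)\le r$ for all $y\in Y$. Then
\[
\sum_{e\in M^*\setminus K}\osc_Y(e)\le\frac{5000\Lambda}{\sqrt\Delta}\,\big(\Lambda\Delta+\xi\cdot r\big).
\]
\end{invariant}

\paragraph{Approach}
Doubling ensures that an unstored edge is unhappy in only $O(\log n)$ rounds. If the prices may fall short of $w_e$ by as much as $w_e$ in those rounds, then averaging over $k$ rounds leaves an error of $O(\log n/k)$. This is how the bound $O(\log n/\eps)$ arises. However, an unhappy edge was happy in some other round, so its shortfall is essentially at most its oscillation. We keep the total oscillation on $M^*\setminus K$ down to $\tO(\sqrt\Delta)$. Then $\tO(1/\sqrt\Delta)$ rounds reduce the error well below $\Delta$.

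The penalty $\Phi$ keeps $\xi\cdot r=\tO(\Delta)$, so Invariant~\ref{inv:rigid} gives the required bound on the oscillation. The metrics supply that invariant for the next phase. Their optimality means that the weights $\lambda^t$ act like an expander of conductance $\sqrt\Delta$ on each neighborhood, which controls the oscillation of near edges. Far edges are not controlled, but they must be overpaid at a rate of about $\sqrt\Delta$ in order to be happy. The prices overpay $M^*$ by only $O(\Delta)$ in total, so the far edges of $M^*$ contribute only $\tO(\sqrt\Delta)$.

\paragraph{Detailed Analysis}
Both invariants hold initially. Invariant~\ref{inv:tight} then says that $\opt\le2$. For Invariant~\ref{inv:rigid}, we have $0\le y_v\le r_v$ for all $y\in Y$, so the left side is at most $\sum_vb_vr_v=\xi\cdot r$.

\begin{lemma}\label{lem:basic}
If a certificate satisfies Invariant~\ref{inv:tight} with $\Delta\le2$, then
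\textup{(a)} $\opt(K)\ge\opt-\Delta-8\eps$, and
\textup{(b)} $\xi_v+\sum_{e\in K,\,e\ni v}\xi_e\le4b_v$ for every vertex $v$.
\end{lemma}

\begin{proof}
For (a), apply the invariant to the price vector from Lemma~\ref{lem:dual} and use $\xi\cdot g\ge0$. For (b), let $y$ be $y^*$ with the price of $v$ raised to $4$. Then $g_v(y)\ge2$, and $g_e(y)\ge2$ for every stored edge at $v$. Also $F_K(y)\le F_K(y^*)+4b_v$. The invariant gives $2(\xi_v+\sum_{e\ni v}\xi_e)\le4b_v+8\eps+\Delta\le8b_v$.
\end{proof}

From now on, fix a phase that starts with both invariants satisfied. Recall that $\eps\le\Delta/128$.

\begin{lemma}\label{lem:caps}
We have $\sum_vb_vs'_v\le8$ and $\psi(0)\le4\Lambda$. Moreover, every price vector $y$ satisfies
\[
\sum_v\frac{b_v}{2}(y_v-s'_v)_+\le F_K(y)-\opt+\Delta+8\eps .
\]
\end{lemma}

\begin{proof}
The list of $v$ sums to at least $b_vs'_v/2$, and all lists together sum to $2w(M)\le4$. This proves the first bound. The scales below $s'_v$ sum to at most $2s'_v$, each vertex has two copies, and $\sum_q\omega_q\le4n$. Hence $\psi(0)\le4\ln(4n)\sum_vb_vs'_v\le32\ln(4n)\le4\Lambda$.

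For the last bound, use the edges of $M$ with $w_e>y(e)$ in the maximum in~\eqref{eq:fF}:
\[
F_K(y)\ge\sum_vb_vy_v+\sum_{e\in M}(w_e-y(e))_+
=w(M)+\sum_v\big(b_v-\deg_M(v)\big)y_v+\sum_{e\in M}(y(e)-w_e)_+ .
\]
For $e=\{u,v\}$ we have $(y(e)-w_e)_+\ge(y_u-w_e)_++(y_v-w_e)_+$. So $F_K(y)-w(M)$ is at least the sum of $(y_v-x)_+$ over all vertices $v$ and all entries $x$ of the list of $v$. At least $b_v/2$ of these entries are at most $s'_v$. Lemma~\ref{lem:basic}(a) completes the proof.
\end{proof}

The next two lemmas are the only uses of the saddle point property. The additive terms $\eps$ and $n^{-5}$ in them leave room for numerical error.

\begin{lemma}\label{lem:prices}
For every round $t$ and every price vector $y$,
\begin{multline*}
f_{K_t}(y_t)+R_t+\kappa\,\xi\cdot(r^t-r^{t-1})+\sum_{e\in K_t}\lambda^t_e|w_e-y(e)|\\
\le F_{K_t}(y)+\frac{\Delta}{32}+\eps+\kappa\sum_i\xi_i\ln\frac{r^t_i}{r^{t-1}_i}\;g_i(y).
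\end{multline*}
\end{lemma}

\begin{proof}
Let $U(y,d)$ be the sum of the first three terms of~\eqref{eq:lag} at $\lambda=\lambda^t$. Move from $(y_t,d_t)$ a fraction $\tau$ of the way to $(y,0)$. This cannot decrease $\Lag_t(\cdot,\cdot,\lambda^t)$. Since $U$ and the $g_i$ are convex and $\Phi$ is nondecreasing,
\[
0\le\tau\big(U(y,0)-U(y_t,d_t)\big)+\kappa\sum_i\xi_i\Big[\Phi\big((1-\tau)g_i(y_t)+\tau g_i(y),r^{t-1}_i\big)-\Phi\big(g_i(y_t),r^{t-1}_i\big)\Big].
\]
The derivative of $\Phi(\cdot,r^{t-1}_i)$ at $g_i(y_t)$ is $c_i=\ln(r^t_i/r^{t-1}_i)$. Dividing by $\tau$ and letting $\tau\to0$ gives
\[
U(y_t,d_t)+\kappa\sum_i\xi_ic_i\,g_i(y_t)\le U(y,0)+\kappa\sum_i\xi_ic_i\,g_i(y).
\]
On the left, $U(y_t,d_t)\ge f_{K_t}(y_t)+R_t$ because $\psi\ge0$. Also $c_i\,g_i(y_t)\ge r^t_i-r^{t-1}_i$. Indeed, either both sides are zero, or $g_i(y_t)=r^t_i$ and the claim follows from $\ln x\ge1-1/x$. On the right, $\gamma\sqrt\Delta\,\psi(0)\le\Delta/32$ by Lemma~\ref{lem:caps}, and
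\[
\lambda^t_e(w_e-y(e))\le2\eps^2(w_e-y(e))_+-\lambda^t_e|w_e-y(e)|
\]
because $x+|x|=2(x)_+$ and $\lambda^t_e\le\eps^2$.
\end{proof}

The radii never decrease and lie between $n^{-4}$ and $8$. So for each $i$ the logarithms in Lemma~\ref{lem:prices} are nonnegative and telescope:
\begin{equation}\label{eq:tele}
\kappa\sum_{t=1}^{2k}\ln\frac{r^t_i}{r^{t-1}_i}\le\kappa\Lambda=\frac{k}{16}.
\end{equation}

\begin{lemma}\label{lem:metric}
For every round $t$, every scale $\sigma$, and every pseudometric $h$ on $X_\sigma$ with values at most $2$,
\[
\sum_{e\in M^*:\ d_{t,\sigma}(e)\le1}h(e)\le\frac{8}{\sqrt\Delta}\sum_{e\in K_t}\lambda^t_e\,h(e)+n^{-5}.
\]
\end{lemma}

\begin{proof}
Write $d=d_{t,\sigma}$. For $p\in P_\sigma$, let $\pi_p$ be the probability distribution on $X_\sigma$ with $\pi_p(q)$ proportional to $\omega_q\exp(-d(p,q))$. Its normalizing constant lies between $1$ and $4n$. Let $\rho_p=\sum_q\pi_p(q)h(p,q)$, and let $\rho_o=0$.

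Replace $d$ by $\min(d+\tau h,\Lambda)$, which is again a pseudometric. No distance decreases, and no distance grows by more than $\tau h$. For $\tau\le1/2$, every distance that was at most $\Lambda-1$ grows by exactly $\tau h$. The replacement cannot decrease $\Lag_t(y_t,\cdot,\lambda^t)$, so letting $\tau\to0$ gives
\[
\gamma\sqrt\Delta\,\sigma\sum_{p\in P_\sigma}b_p\sum_{q:\ d(p,q)\le\Lambda-1}\pi_p(q)h(p,q)\le\gamma\sigma\sum_{e\in K_t}\lambda^t_e\,h(e).
\]
The omitted points $q$ have total $\pi_p$-probability at most $4n\exp(1-\Lambda)$, and $\sum_pb_p\le2n^2$. Therefore
\begin{equation}\label{eq:rho}
\sum_{p\in P_\sigma}b_p\rho_p\le\frac1{\sqrt\Delta}\sum_{e\in K_t}\lambda^t_e\,h(e)+n^{-10}.
\end{equation}

We claim that $h(p,p')\le8(\rho_p+\rho_{p'})$ whenever $d(p,p')\le1$. If $p,p'\in P_\sigma$, then $\pi_p\le\exp(2)\,\pi_{p'}$ by the triangle inequality for $d$. Averaging $h(p,p')\le h(p,q)+h(p',q)$ over $q\sim\pi_p$ proves the claim. If $p\in P_\sigma$ and $p'=o$, then $\pi_p(o)\ge2n\exp(-1)/(4n)\ge1/8$, so $h(p,o)\le8\rho_p$. If $p=p'=o$, the claim is trivial. Finally, each $p\in P_\sigma$ is an end of at most $b_p$ edges of $M^*$, so summing the claim and applying~\eqref{eq:rho} proves the lemma.
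\end{proof}

\begin{lemma}\label{lem:radii}
For every outcome of the sampling, $\sum_{t=1}^{2k}R_t\le3k\Delta$ and $\xi\cdot r^{2k}\le49\Lambda\Delta$.
\end{lemma}

\begin{proof}
Sum Lemma~\ref{lem:prices} over all rounds with $y=y^*$. We have $F_{K_t}(y^*)\le\opt+8\eps$, and $\xi\cdot g(y^*)\le\Delta+8\eps$ by Invariant~\ref{inv:tight}. By Observation~\ref{obs:weak} and Lemma~\ref{lem:basic}(a), $f_{K_t}(y_t)\ge\opt-\Delta-8\eps$. With~\eqref{eq:tele}, this gives
\[
\sum_tR_t+\kappa\,\xi\cdot(r^{2k}-r^0)\le2k\Big(\Delta+\frac{\Delta}{32}+17\eps\Big)+\frac{k}{16}(\Delta+8\eps)\le3k\Delta .
\]
Both terms on the left are nonnegative. Finally, $3k\Delta/\kappa=48\Lambda\Delta$, and $\xi\cdot r^0\le4Nn^{-4}\le\eps$ by Lemma~\ref{lem:basic}(b).
\end{proof}

\begin{lemma}\label{lem:sample}
With probability at least $1-2k\exp(-n)$, we have $Q_t\le2n^2$ for all $t\le2k+1$. In that case, each edge $e$ is unhappy in at most $\Lambda$ of the rounds $t$ with $e\notin K_t$.
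\end{lemma}

\begin{proof}
Condition on everything before round $t$. A coordinate of $\tilde y_t$ and an edge of a spanner can each be written in $\Lambda$ bits, so there are at most $2^{7n\Lambda^2}$ possible summaries. A summary determines which edges are unhappy. For a fixed summary, let $B$ be the set of unhappy edges outside $K_{t-1}$ whose sampling probability is less than $1$. The expected number of sampled edges of $B$ is $\mu=S\,I_t(B)/Q_t$. If $\mu\ge100n\Lambda^2$, then by the Chernoff bound fewer than $\mu/2$ are sampled with probability at most $\exp(-8n\Lambda^2)$. By a union bound, with probability at least $1-\exp(-n)$ this happens for no summary.

Now take the summary that the algorithm computes. By~\eqref{eq:beta} and $\tilde y_t\ge y_t$, every unhappy edge of $K_t$ contributes more than $\eps^2\eta$ to $R_t$. Hence $\mu\le100n\Lambda^2+2R_t/(\eps^2\eta)$. Edges with sampling probability $1$ are stored, so $Q_{t+1}\le Q_t+I_t(B)=Q_t(1+\mu/S)$. By Lemma~\ref{lem:radii}, the values of $\mu$ over the whole phase sum to at most
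\[
200kn\Lambda^2+\frac{6k\Delta}{\eps^2\eta}=200kn\Lambda^2+\frac{192kN}{\eps^2}\le S .
\]
Thus $Q_t\le3Q_1\le2n^2$ throughout. If $e\notin K_t$ has been unhappy in $j$ of the first $t$ rounds, then $2^j\le Q_{t+1}$, and so $j\le\Lambda$.
\end{proof}

Assume from here on that the event of Lemma~\ref{lem:sample} holds, and define
\[
\bar\beta=\frac1k\sum_{t=k+1}^{2k}\ \sum_{e\in M^*\setminus K'}\beta_t(e).
\]

\begin{lemma}\label{lem:average}
Every price vector $y$ satisfies
\[
\frac{\gamma}{\Lambda}\bar\beta+\sum_{e\in K'}\bar\lambda_e|w_e-y(e)|\le\frac{17}{16}\big(F_{K'}(y)-\opt\big)+\frac{\Delta}{6}.
\]
In particular, $\bar\beta\le32\Lambda^2\sqrt\Delta$.
\end{lemma}

\begin{proof}
Let $Y=\{y_1,\dots,y_{2k}\}$. For $e=\{u,v\}\in M^*\setminus K$, put $L_e=\osc_Y(e)+\frac{2\gamma}{\Lambda}(s'_u+s'_v)$. Invariant~\ref{inv:rigid} with $r=r^{2k}$, together with Lemmas~\ref{lem:radii} and~\ref{lem:caps}, gives
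\[
\sum_{e\in M^*\setminus K}L_e\le\frac{5000\Lambda}{\sqrt\Delta}\cdot50\Lambda\Delta+\frac{16\gamma}{\Lambda}\le3\cdot10^5\Lambda^2\sqrt\Delta .
\]
Take $t>k$ and $e\in M^*\setminus K_t$. If $e$ is happy in round $t$, then
\begin{equation}\label{eq:happy}
y_t(e)\ge w_e+\frac{\gamma}{\Lambda}\beta_t(e)-3\eta .
\end{equation}
Suppose instead that $e$ is unhappy. Since $k>\Lambda$, Lemma~\ref{lem:sample} shows that $e$ was happy in one of the first $k$ rounds, so $y_t(e)\ge w_e-3\eta-\osc_Y(e)$. By~\eqref{eq:beta}, inequality~\eqref{eq:happy} then fails by at most $L_e$. For each edge this occurs in at most $\Lambda$ rounds.

Apply Observation~\ref{obs:weak} to $M^*$ in each round $t>k$, and average. Since $|M^*|\le N/2$ and $K_t\subseteq K'$,
\[
\frac1k\sum_{t=k+1}^{2k}f_{K_t}(y_t)\ge\opt+\frac{\gamma}{\Lambda}\bar\beta-\frac{3\eta N}{2}-\frac{\Lambda}{k}\sum_{e\in M^*\setminus K}L_e
\ge\opt+\frac{\gamma}{\Lambda}\bar\beta-\frac{3\Delta}{64}-\frac{\Delta}{64}.
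\]
Now average Lemma~\ref{lem:prices} over the same rounds. By~\eqref{eq:tele} and Invariant~\ref{inv:tight},
\[
\frac1k\sum_{t=k+1}^{2k}f_{K_t}(y_t)+\sum_{e\in K'}\bar\lambda_e|w_e-y(e)|
\le F_{K'}(y)+\frac{\Delta}{32}+\eps+\frac1{16}\big(F_{K'}(y)-\opt+\Delta\big).
\]
The two displays give the first claim, because $\frac1{16}+\frac1{32}+\frac1{128}+\frac1{16}\le\frac16$. Taking $y=y^*$ yields $\frac{\gamma}{\Lambda}\bar\beta\le8.5\eps+\Delta/6\le\Delta/4$, which is the second claim.
\end{proof}

It remains to verify the invariants for the new certificate $(K',s',\xi')$. Let $g'$ denote its deviations.

\begin{lemma}\label{lem:inv1}
The new certificate satisfies Invariant~\ref{inv:tight} with error bound $\Delta/2$.
\end{lemma}

\begin{proof}
Let $Z=F_{K'}(y)-\opt$. Add $1/16$ times the last bound of Lemma~\ref{lem:caps} to Lemma~\ref{lem:average}, and drop the term $\frac\gamma\Lambda\bar\beta\ge0$:
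\[
2\,\xi'\cdot g'(y)=\sum_{e\in K'}\bar\lambda_e|w_e-y(e)|+\sum_v\frac{b_v}{32}(y_v-s'_v)_+
\le\frac98Z+\frac\Delta6+\frac{\Delta+8\eps}{16}\le\frac98\Big(Z+\frac\Delta2\Big).
\]
The left side is nonnegative, so $\xi'\cdot g'(y)\le Z+\Delta/2$.
\end{proof}

\begin{lemma}\label{lem:inv2}
The new certificate satisfies Invariant~\ref{inv:rigid} with error bound $\Delta/2$.
\end{lemma}

\begin{proof}
Let $Y$ and $r$ satisfy $g'(y)\le r$ for all $y\in Y$. For a pair $y,y'\in Y$, define
\[
a_v=\min(y_v,s'_v)-\min(y'_v,s'_v).
\]
Then $|a_v|\le s'_v\le2$ and $|a_v-(y_v-y'_v)|\le r_v$. We split $a_v$ among the scales using
\[
T_\sigma(x)=\mathrm{sign}(x)\cdot\min\big((|x|-\sigma)_+,\,\sigma\big).
\]
This function is odd and $1$-Lipschitz, and it vanishes on $[-\sigma,\sigma]$. For $|x|\le2$ we have $|x-\sum_\sigma T_\sigma(x)|\le2^{1-\Lambda}$.

Map $X_\sigma$ to the real line by $v^\pm\mapsto\pm T_\sigma(a_v)$ and $o\mapsto0$. Let $h_\sigma(p,q)$ be the largest distance between the images of $p$ and $q$ over all pairs $y,y'\in Y$. This is a pseudometric with values at most $2\sigma$. Since $T_\sigma(a_v)=0$ whenever $s'_v\le\sigma$, every edge $e=\{u,v\}$ has
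\[
h_\sigma(e)=\max_{y,y'\in Y}|T_\sigma(a_u)+T_\sigma(a_v)| .
\]
The properties of $a$ and $T_\sigma$ therefore give
\begin{align}
\osc_Y(e)&\le r_u+r_v+2^{2-\Lambda}+\sum_\sigma h_\sigma(e)&&\text{for all }e\in E,\label{eq:osc}\\
h_\sigma(e)&\le\max_{y,y'\in Y}|a_u+a_v|\le2r_e+r_u+r_v&&\text{for all }e\in K'.\label{eq:stored}
\end{align}

Fix a round $t>k$. At each scale, bound the far edges by $h_\sigma\le2\sigma$, and bound the near edges by Lemma~\ref{lem:metric} and~\eqref{eq:stored}. Summing over the scales and averaging over $t$ gives
\[
\sum_{e\in M^*\setminus K'}\sum_\sigma h_\sigma(e)\le2\bar\beta+\frac{8\Lambda}{\sqrt\Delta}\sum_{e=\{u,v\}\in K'}\bar\lambda_e(2r_e+r_u+r_v)+\Lambda n^{-5}.
\]
By Lemma~\ref{lem:inv1}, Lemma~\ref{lem:basic}(b) applies to $\xi'$. Since $\bar\lambda_e=2\xi'_e$ and $b_v=64\xi'_v$, the sum on the right is at most
\[
4\sum_{e\in K'}\xi'_er_e+8\sum_vb_vr_v\le512\,\xi'\cdot r .
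\]
The terms $r_u+r_v$ in~\eqref{eq:osc} sum over $M^*$ to at most $\sum_vb_vr_v\le64\,\xi'\cdot r$. Also $2^{2-\Lambda}|M^*|+\Lambda n^{-5}\le\eps$. Using $\bar\beta\le32\Lambda^2\sqrt\Delta$, we conclude that
\[
\sum_{e\in M^*\setminus K'}\osc_Y(e)\le64\Lambda^2\sqrt\Delta+\eps+\Big(\frac{4096\Lambda}{\sqrt\Delta}+64\Big)\xi'\cdot r
\le\frac{5000\Lambda}{\sqrt{\Delta/2}}\Big(\frac{\Lambda\Delta}{2}+\xi'\cdot r\Big).\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:rounds}
Algorithm~\ref{alg:main} performs $O(\log^3n/\sqrt\eps)$ rounds. With high probability, it stores $\tO(N/\eps^3)$ edges and returns a $b$-matching of weight at least $(1-136\eps)\opt$.
\end{theorem}

\begin{proof}
The values of $k$ grow geometrically, and the last is $O(\Lambda^3/\sqrt\eps)$. This gives the number of rounds. A sample has expected size at most $S$, so its size is at most $2S$ with probability at least $1-\exp(-S/3)$. A phase therefore stores at most $4kS=\tO(N/\eps^3)$ edges, and there are $O(\log n)$ phases.

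By Lemmas~\ref{lem:sample}, \ref{lem:inv1} and~\ref{lem:inv2} and induction on the phases, with high probability both invariants hold at termination. Then $\Delta<128\eps$, so Lemma~\ref{lem:basic}(a) gives $\opt(K)\ge\opt-136\eps\ge(1-136\eps)\opt$.
\end{proof}

Replacing $\eps$ by $\eps/136$ gives a $(1-\eps)$-approximation. We abort any run in which $Q_t>2n^2$ or a sample has more than $2S$ edges. The resource bounds then hold for the incorrect weight scalings as well.

\subsection{Semi-Streaming Implementation}

\begin{lemma}\label{lem:stream}
Algorithm~\ref{alg:main} can be implemented with two passes per round and $\tO(N/\eps^3)$ space, in both insertion-only and dynamic streams.
\end{lemma}

\begin{proof}
Only Line~\ref{line:sample} accesses the input. We keep the stored edges, the certificate, the radii, the running sum of the $\lambda^t$, and the summaries of the current phase. Each summary takes $\tO(n)$ space. From these data we can compute $I_t(e)$ when $e$ arrives. One pass computes $Q_t$ and a second draws the sample. By Lemma~\ref{lem:solve}, Line~\ref{line:saddle} fits in the same space. One initial pass counts the edges in each power-of-two weight class, which determines $w_{\max}$ up to a factor of $2$.

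In a dynamic stream, these counts and $Q_t$ are sums over the final edge set, so deletions are simply subtracted. We make the sampling decisions with a fresh $16n\Lambda^2$-wise independent hash function in each round, so that all updates to an edge receive the same decision. A standard sparse recovery sketch of size $\tO(S)$ returns the sampled edges that survive, or reports that there are more than $2S$. Limited independence suffices for the tail bounds: a sum of $j$-wise independent $[0,1]$-valued variables with mean $\mu\ge6j$ deviates from $\mu$ by at least $\mu/2$ with probability at most $\exp(-\lfloor j/2\rfloor)$~\cite{SSS95}. With $j=16n\Lambda^2$ this is the bound used in Lemma~\ref{lem:sample}. It also bounds the sample size, after padding the sum with constants so that its mean is $S$.
\end{proof}

\subsection{Blackboard and MPC Implementations}

\begin{lemma}\label{lem:dist}
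Each round of Algorithm~\ref{alg:main} can be simulated in $O(1)$ blackboard rounds or $O(1)$ MPC rounds. The blackboard protocol writes $\tO(N/\eps^3)$ bits in total. The MPC algorithm uses $\tO(N/\eps^3)$ space per machine and $\tO(m+N/\eps^3)$ total space.
\end{lemma}

\begin{proof}
In the blackboard model, each player writes the total importance of its unstored edges, and then writes its sampled edges. The remaining steps are deterministic functions of the board, so every player can perform them.

In MPC, the edges occupy $O(1+m\eps^3/N)=O(n)$ machines, and one more machine acts as coordinator. The coordinator adds up the local importances, announces $Q_t$, collects the sample, and computes the summary. To broadcast the summary, it sends one piece to each machine, and each machine forwards its piece to all the others. This uses $\tO(n)$ communication per machine. In both models, $w_{\max}$ is found in $O(1)$ initial rounds.
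\end{proof}

Theorem~\ref{thm:rounds} and Lemmas~\ref{lem:stream}, \ref{lem:dist} and~\ref{lem:solve} prove Theorems~\ref{thm:mwm} and~\ref{thm:bm}.

\appendix

\section{Approximate Duality with Vertex Prices}\label{app:dual}

We use the Edmonds--Johnson description of the convex hull of the $b$-matchings inside $K$; see~\cite[Chapter~33]{Sch03}. It consists of the constraints $0\le x_e\le1$, the degree constraints $\sum_{e\ni v}x_e\le b_v$, and the blossom constraints
\[
x(K[W])+x(D)\le\frac{j-1}{2}\qquad\text{whenever } j=\sum_{v\in W}b_v+|D|\text{ is odd}.
\]
Here $W\subseteq V$, the set $K[W]$ contains the edges of $K$ inside $W$, and $D$ is any set of edges of $K$ with exactly one endpoint in $W$.

\begin{proof}[Proof of Lemma~\ref{lem:dual}]
Consider the linear program that maximizes $w\cdot x$ subject to these constraints, keeping only the blossom constraints with $3\le j\le1/\eps$. Those with $j=1$ are vacuous. The degree constraints and $x\le1$ imply $x(K[W])+x(D)\le j/2$. So if $x$ is feasible, then $(1-\eps)x$ also satisfies the constraints with $j>1/\eps$. The value of the program is therefore at most $\opt(K)/(1-\eps)$.

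Write each constraint $x_e\le1$ and each retained blossom constraint as $x(B)\le c_B$. Then $|B|\le c_B/\eps$, because for a blossom constraint $|B|\le\binom{|W|}{2}+|D|\le\binom j2=j\,c_B$. Let $(y,z)$ be an optimal dual solution. Then $y\le2$, since all weights are at most $2$. Dual feasibility says that $(w_e-y(e))_+\le\sum_{B\ni e}z_B$. Hence every $b$-matching $M\subseteq K$ has $\sum_{e\in M}(w_e-y(e))\le\sum_Bc_Bz_B$, and
\[
\sum_{e\in K}(w_e-y(e))_+\le\sum_B|B|z_B\le\frac1\eps\sum_Bc_Bz_B .
\]
Using $\eps\le1/4$ and $\opt(K)\le2$, we obtain
\[
F_K(y)\le(1+2\eps)\Big(\sum_vb_vy_v+\sum_Bc_Bz_B\Big)\le\frac{1+2\eps}{1-\eps}\,\opt(K)\le\opt(K)+8\eps.\qedhere
\]
\end{proof}

\section{Computing the Saddle Point}\label{app:solve}

\begin{lemma}\label{lem:solve}
In polynomial time and $\tO(|K_t|+N)$ space, one can compute a feasible triple $(y_t,d_t,\lambda^t)$ for which Lemmas~\ref{lem:prices} and~\ref{lem:metric} hold. Its entries have $O(\log n)$ bits, and $d_t$ is represented implicitly.
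\end{lemma}

\begin{proof}
Suppose a triple has \emph{gap} at most $\zeta$, meaning that
\[
\max_\lambda\Lag_t(y_t,d_t,\lambda)-\min_{y,d}\Lag_t(y,d,\lambda^t)\le\zeta .
\]
Then the second term of~\eqref{eq:lag} is within $\zeta$ of $R_t$, and no change of $(y_t,d_t)$ decreases $\Lag_t$ by more than $\zeta$. Repeat the proofs of Lemmas~\ref{lem:prices} and~\ref{lem:metric} with $\tau=\sqrt\zeta$ in place of the limit. All coefficients are at most $\mathrm{poly}(n)$. The derivatives of $\psi$ and $\Phi$ are $\mathrm{poly}(n)$-Lipschitz, where for $\Phi$ we use $r_i\ge n^{-4}$. Each inequality thus acquires an error of $\mathrm{poly}(n)\sqrt\zeta$. For $\zeta=n^{-C}$ with $C$ a large constant, the terms $\eps$ and $n^{-5}$ absorb this error.

To find such a triple in small space, introduce a length $x_{\sigma,e}\in[0,\Lambda]$ for each scale $\sigma$ and each $e\in K_t$. Join the ends of $e$ in $X_\sigma$ by an edge of that length, and let $d(x)$ consist of the shortest-path distances truncated at $\Lambda$. In~\eqref{eq:lag}, replace $d_\sigma(e)$ by $x_{\sigma,e}$ in $\ell_d(e)$, and replace $\psi(d)$ by $\psi(d(x))$. Each distance is concave in $x$, and $\psi$ is convex and nonincreasing, so the new function is convex in $(y,x)$.

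The gap of $(y,d(x),\lambda)$ in the original problem is at most the gap of $(y,x,\lambda)$ in the new one. For the maximum, this holds because $d(x)_\sigma(e)\le x_{\sigma,e}$. For the minimum, it holds because any $d\in\mathcal D$ gives lengths $x_{\sigma,e}=d_\sigma(e)$ with $d(x)\ge d$.

The new problem is a $\mathrm{poly}(n)$-Lipschitz convex--concave problem over boxes of dimension $\tO(|K_t|+n)$. Projected subgradient descent--ascent with averaging reaches gap $\zeta$ in $\mathrm{poly}(n)$ steps, at $O(\log n)$ bits of precision. A subgradient requires one maximum weight $b$-matching in $K_t$, which takes polynomial time and near-linear space~\cite{Gab18}. It also requires one shortest-path tree for each point and scale, and these can be processed one at a time.
\end{proof}

\end{document}
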